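\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title{Borel Summability of the $\phi^4_2$ Theory in the Broken Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The loop expansion of the two-dimensional double-well $\phi^4$ theory around one of its minima is shown to be Borel summable in infinite volume. At weak coupling its sum gives the pressure and the Schwinger functions of the corresponding phase. The proof combines a cluster expansion with cells adapted to the phase boundaries and a complex dilation of space-time. It applies to every symmetric polynomial double well with nondegenerate minima.
\end{abstract}

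\textbf{keywords}
Constructive Field Theory; Cluster Expansion; Borel Summability; Spontaneous Symmetry Breaking

\textbf{Mathematics Subject Classification}
81T08

\section{Introduction}

Bosonic perturbation series diverge \cite{J65}, and Borel summability is the usual sense in which they may still determine a field theory. For the weak $\phi^4$ interaction it was proved with a space cut-off in \cite{S70}, in infinite two-dimensional volume in \cite{EMS75}, and in three dimensions in \cite{MS77}. The loop vertex expansion has since provided another approach in two dimensions \cite{RW15,R26}. All these results concern the expansion around the bottom of a single well.

Less is known for a double well. Glimm, Jaffe and Spencer \cite{GJS76} constructed the two phases of $\phi^4_2$ and showed that perturbation theory is asymptotic in each. Summability was left open; see \cite[Section 23.2]{GJ87} and \cite[Section 2]{SSV18}. It fails for the double well of quantum mechanics. Serone, Spada and Villadoro \cite{SSV18} argued nonrigorously that it holds in the field theory, because Derrick's scaling argument \cite{D64} excludes real instantons. We know of no earlier proof. The obstacle is that summability requires estimates up to imaginary values of the loop parameter $\hbar$. There the classical weight $e^{-\mathrm{const}\cdot L/\hbar}$ of a phase boundary of length $L$ has modulus one, and the Peierls argument breaks down.

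Here we prove summability in the broken phase at weak coupling, for the pressure and for all Schwinger functions smeared with a dense class of test functions. From Zhao's expansion \cite{Z19} we take the form of the recursive covariance interpolation. The cells are added one at a time at the ends of propagators, and the covariance is cut by their characteristic functions, so their shapes are unrestricted. Our new cell is the neighbourhood of whatever phase boundary the propagator reaches. No cut then crosses a phase boundary, and the gradient energy of the boundary survives the interpolation. Unlike \cite{Z19}, we keep an auxiliary lattice, which carries the phase labels. The interpolation itself goes back to \cite{GJS74}, and cells containing phase boundaries also occur in \cite{BF80}.

Two further ingredients take us past imaginary $\hbar$. The first is a complex dilation, used in \cite{EMS75} for a single well. In two dimensions it rotates the potential and leaves the gradient term unchanged, so it plays the part of Derrick's argument. The second is a contour on which each mode of the field is real up to a threshold and is bent beyond it. It reduces stability to a classical variational inequality, in the spirit of \cite{BG20}, which we prove by the Modica--Mortola argument \cite{M87}.

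\section{Expansion}

Let $U\ge0$ be an even polynomial of degree $2k$ whose only real zeros are $\pm1$, with $U''(1)=1$. The $\phi^4$ theory is $U(\varphi)=(\varphi^2-1)^2/8$. Let $d\mu$ be the Gaussian measure with covariance $C=(1-\Delta)^{-1}$ on $\mathbb R^2$. Colons denote Wick ordering with respect to $C$. We use the standard finite volume theory, in particular hypercontractivity and Nelson's estimate \cite{S74,GJ87}. Put
\begin{align}
\hbar=g^2,\qquad \varphi=1+g\phi,\qquad I_g(\phi)=g^{-2}U(1+g\phi)-\tfrac12\phi^2 .
\end{align}
For $\Lambda=[-n,n]^2$, $n\in\mathbb N$, define
\begin{gather}
Z_\Lambda=\int d\mu\,e^{-\int_\Lambda\wick{I_g(\phi)}},\qquad p_\Lambda=|\Lambda|^{-1}\ln Z_\Lambda,\notag\\
S_{r,\Lambda}(f_1,\dots,f_r)=Z_\Lambda^{-1}\int d\mu\,e^{-\int_\Lambda\wick{I_g(\phi)}}\prod_{i=1}^r\varphi(f_i).
\end{gather}
This is the theory with action $\hbar^{-1}\int(\frac12|\nabla\varphi|^2+U(\varphi))$ and plus boundary condition: outside $\Lambda$ the potential is replaced by its parabola at $+1$.

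For fixed $\Lambda$ these quantities are smooth in $g\in(-1,1)$. Indeed, $I_g+\frac12\phi^2$ has bounded coefficients, and its Wick ordering with variance $v$ is at least $-\mathrm{const}\,(1+v)^k$. Nelson's estimate therefore applies to it uniformly in $g$. The remaining factor $\exp(\frac12\int_\Lambda\wick{\phi^2})$ lies in some $L^q$ with $q>1$, since $\|\one_\Lambda C\one_\Lambda\|<1$. The substitution $\phi\to-\phi$ shows that the quantities are even in $g$. Their Taylor series in $\hbar$ are the Feynman loop expansions.

Let $\mathcal G$ be the linear span of the polynomials times Gaussians $e^{-s|x-x_0|^2}$, $s>0$. It is dense in $\mathcal S(\mathbb R^2)$.

\begin{theorem}
There are $\hbar_0,\eta,K_0>0$, depending only on $U$, with the following property. Let $\mathcal F_\Lambda$ be $p_\Lambda$, or $S_{r,\Lambda}(f_1,\dots,f_r)$ with $f_i\in\mathcal G$, and let $\sum a_{i,\Lambda}\hbar^i$ be its Taylor series. As $\Lambda\uparrow\mathbb R^2$, the limits $a_i=\lim a_{i,\Lambda}$ and $\mathcal F(\hbar)=\lim\mathcal F_\Lambda$, $0<\hbar<\hbar_0$, exist. The function $\mathcal F$ extends holomorphically to $0<|\hbar|<\hbar_0$, $|\arg\hbar|<\frac\pi2+\eta$, where, for some constant $K_{\mathcal F}$ and all $n$,
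\begin{align}\label{main}
\Big|\mathcal F(\hbar)-\sum_{i<n}a_i\hbar^i\Big|\le K_{\mathcal F}K_0^n\,n!\,|\hbar|^n .
\end{align}
\end{theorem}

By the Watson--Nevanlinna theorem \cite{S80}, it follows that $\mathcal B(t)=\sum a_it^i/i!$ converges near $0$, continues analytically along the positive axis, and satisfies
\begin{align}
\mathcal F(\hbar)=\hbar^{-1}\int_0^\infty dt\,e^{-t/\hbar}\mathcal B(t),\qquad 0<\hbar<\hbar_0 .
\end{align}
The case $r=1$ gives the spontaneous magnetization.

We first introduce a parameter $b$ near $1$ which implements dilations. Let $a=(4\pi)^{-1}\ln b$, so that $\wick{e^{a\partial^2/2}I_g}$ is the Wick ordering of $I_g$ with respect to $(b-\Delta)^{-1}$. For a square $\Lambda'=[-n',n']^2$ with $n'>n$, set
\begin{align}\label{Zb}
Z_{\Lambda,\Lambda'}=\int d\mu\,\exp\Big\{-\frac{b-1}2\int_{\Lambda'}\wick{\phi^2}-b\int_\Lambda\wick{e^{a\partial^2/2}I_g(\phi)}\Big\},
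\end{align}
and define $S_{r,\Lambda,\Lambda'}$ accordingly. We also allow $\Lambda=\varnothing$.

Let $b=m^2\ge1$. After normalization, the quadratic term changes the covariance to $(1+(b-1)\one_{\Lambda'}-\Delta)^{-1}$. This exceeds $(b-\Delta)^{-1}$ by a positive operator, whose kernel is bounded by that of $(b-1)C\one_{\mathbb R^2\setminus\Lambda'}C$. The kernel tends to zero locally uniformly as $\Lambda'\uparrow\mathbb R^2$. Realizing it as an independent field, we see that the interaction converges in $L^2$, while Nelson's estimate bounds its exponential uniformly. Since $\phi(mx)$ has covariance $(m^2-\Delta)^{-1}$ under $d\mu$, we obtain
\begin{align}\label{scaling}
\lim_{\Lambda'}\frac{Z_{\Lambda,\Lambda'}}{Z_{\varnothing,\Lambda'}}=Z_{m\Lambda},\qquad
\lim_{\Lambda'}S_{r,\Lambda,\Lambda'}(f_1^{[m]},\dots,f_r^{[m]})=S_{r,m\Lambda}(f_1,\dots,f_r),
\end{align}
where $f^{[m]}(x)=m^2f(mx)$.

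Next we introduce phase labels, as in \cite{GJS76}. Until complex parameters are mentioned, $g$ and $b$ are positive. The letter $Q$ denotes a closed unit lattice square, and $f_Q$ is the average of $f$ over $Q$. Unions of squares are called disjoint if they share no square. Their connectedness is understood through common edges.

A spin configuration $\sigma$ assigns $\pm1$ to each square, with $\sigma=1$ outside $\Lambda$. Let $\partial\sigma$ be the set of edges separating opposite spins, and let $N_\sigma$ be the union of the squares touching $\partial\sigma$. All other squares are \emph{regular}. Link two edges of $\partial\sigma$ if they touch a common square, and call the resulting components \emph{contours}. The \emph{support} of a contour is the union of the squares touching it. Each contour is the boundary of a unique spin configuration, and $\sigma$ is the product of these configurations. Conversely, any contours with disjoint supports may occur together.

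Let $h$ be the convolution of $\sigma$ with a fixed smooth probability density supported in $|x|\le\frac14$. Then $h=\sigma$ on regular squares, and $\nabla h$ vanishes near the boundary of every support. The entire function
\begin{align}
\chi(z)=(2\pi)^{-1/2}\int_0^\infty ds\,e^{-(z-s)^2/2}
\end{align}
satisfies $\chi(z)+\chi(-z)=1$. For each $Q\subset\Lambda$ we insert $1=\sum_{\sigma_Q}\chi(\sigma_Q\sqrt b\,\varphi_Q/g)$ in \eqref{Zb}. In each term we translate $\phi$ by $(h-1)/g$, so that $\varphi=h+g\phi$. By the Cameron--Martin formula the integrand becomes $\prod_{Q\subset\Lambda'}F_Q$, where
\begin{gather}
F_Q(\sigma,\phi)=\chi\big(\sigma_Q\sqrt b\,(h_Q+g\phi_Q)/g\big)\,e^{-W_Q},\qquad
W_Q=g^{-2}\int_Qdx\,\wick{P_x(g\phi)},\notag\\
P_x(w)=\tfrac12|\nabla h|^2-w\Delta h+b\,\widetilde U_x(h+w)-\tfrac12w^2-g^2J\big(\sigma(h+w)-1\big).
\end{gather}
For $x\in\Lambda$ we put $U_x=U$ and $\widetilde U_x=e^{ag^2\partial^2/2}U-\frac12ag^2$. For $x\notin\Lambda$ we put $U_x(\varphi)=\widetilde U_x(\varphi)=\frac12(\varphi-\sigma(x))^2$ and omit the factor $\chi$. We have added a complex source $J$ with $\|J\|_\infty\le1$, which is zero in \eqref{Zb}. The factor $F_Q$ involves only the spins of the squares touching $Q$, and
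\begin{align}\label{flip}
F_Q(-\sigma,-\phi)=F_Q(\sigma,\phi).
\end{align}
Suppose that $f_i$ is supported in a square $Q_i^*\subset\Lambda'$, and take $J=\sum\tau_if_i$. Then
\begin{align}\label{source}
S_{r,\Lambda,\Lambda'}=\partial_{\tau_1}\cdots\partial_{\tau_r}\frac{e^{\int J}Z^*}{Z_{\Lambda,\Lambda'}}\Big|_{\tau=0},\qquad
Z^*=\sum_\sigma\prod_{i=1}^r\sigma_{Q_i^*}\int d\mu\prod_{Q\subset\Lambda'}F_Q .
\end{align}

We now generate the clusters. A \emph{cell} is a regular square or the support of a contour. For a union $Y$ of cells write $F_Y=\prod_{Q\subset Y}F_Q$, and let $\langle\cdot\rangle$ be the Gaussian expectation. Temporarily replace $C$, also in the Wick ordering, by the approximation $0\le C^\kappa\le C$ defined in Section 3. It has finite rank on bounded sets.

Start with a cell $D_1$ in a union of cells $Y'$. If $D_1,\dots,D_n$ have been produced and $Y_n$ is their union, set, as in \cite{Z19},
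\begin{align}
C_{t_1,\dots,t_n}=t_nC_{t_1,\dots,t_{n-1}}+(1-t_n)\big(\one_{Y_n}C_{t_1,\dots,t_{n-1}}\one_{Y_n}+\one_{Y_n^{\mathsf c}}C^\kappa\one_{Y_n^{\mathsf c}}\big),
\end{align}
beginning with $C^\kappa$. At $t_n=0$ the expectation factorizes. Differentiation in $t_n$ inserts
\begin{align}
\sum_{i\le n}t_i\cdots t_{n-1}\sum_{\substack{Q'\subset D_i\\ Q\subset Y'\setminus Y_n}}\mathcal L_{Q',Q},\qquad
\mathcal L_{Q',Q}=\int_{Q'}\!dx'\!\int_Q\!dx\,C^\kappa(x',x)\frac{\delta^2}{\delta\phi(x')\delta\phi(x)} .
\end{align}
This is legitimate because the covariances are bounded by $1$, while $F_{Y'}$ and its derivatives are $O(e^{\|\phi\|_2^2/4})$ on the relevant finite-dimensional space. In each term we let $D_{n+1}$ be the cell containing $Q$ and repeat. The outcome is
\begin{gather}
\langle F_{Y'}\rangle=\sum_{D_1\subset Y\subset Y'}\langle F_Y\rangle^T\langle F_{Y'\setminus Y}\rangle,\label{rec}\\
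\langle F_Y\rangle^T=\sum\int_{[0,1]^{n-1}}\!dt\,\prod_{i=2}^n\big(t_{\pi(i)}\cdots t_{i-2}\big)\int d\mu_t\Big(\prod_{i=2}^n\mathcal L_{Q_i',Q_i}\Big)F_Y .\label{tree}
\end{gather}
The last sum runs over the orderings $D_2,\dots,D_n$ of the other cells of $Y$, the maps with $\pi(i)<i$, and the squares $Q_i'\subset D_{\pi(i)}$, $Q_i\subset D_i$. The covariance $C_t$ of $d\mu_t$ equals $t_i\cdots t_{l-1}C^\kappa$ on $D_i\times D_l$ for $i\le l$. By \eqref{rec}, $\langle F_Y\rangle^T$ is the joint cumulant of the $F_D$, $D\subset Y$. We use this as its definition when there is no cut-off.

Put $\zeta(Y,\sigma)=\langle F_Y\rangle^T$, except that $\zeta(Q,\sigma)=\langle F_Q\rangle-1$ for a single regular square. Iterating \eqref{rec} expresses $Z^*$ as a sum over families of pairs $(Y_l,\sigma_l)$, with the $Y_l$ disjoint, $N_{\sigma_l}\subset Y_l$ and $\sigma=\prod\sigma_l$.

For each $Y$ choose, covariantly under lattice translations, a smallest connected union of squares $\widehat Y\supset Y$. Divide a family into its components under the relation that two sets $\widehat Y_l$ share a square. For one component let $X=\bigcup\widehat Y_l$ and $\sigma^X=\prod\sigma_l$. No contour of another component touches $X$. Hence $\sigma\sigma^X$ is constant on the squares touching $X$, and \eqref{flip} gives $\zeta(Y_l,\sigma)=\zeta(Y_l,\sigma^X)$. Therefore
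\begin{align}\label{gas}
Z^*=\sum_{\{X\}\ \mathrm{disjoint}}\ \prod_X\mathsf w(X),\qquad
\mathsf w(X)=\sum\prod_{i=1}^r\sigma^X_{Q_i^*}\prod_l\zeta(Y_l,\sigma^X),
\end{align}
where the second sum is over one-component families with $\bigcup\widehat Y_l=X$.

To state the estimate on $\zeta$ we need three small parameters, chosen in the order $\epsilon$, $\delta$, $g_0$. Put $\gamma=\delta^2$, $\eta=\epsilon\gamma$ and
\begin{align}
\Omega=\big\{(g,b):\ &0<|g|<g_0,\quad |\arg g|<\tfrac\pi4+\tfrac\eta2,\notag\\
&|\ln b|<3\gamma,\quad |\arg b-2\arg g|<\tfrac\pi2-\gamma\big\}.
\end{align}
This set is convex in $(\ln g,\ln b)$. A \emph{ray} $\mathfrak r$ is a subset of $\Omega$ obtained by fixing $b$ and $\arg g$. For integers $M\ge1$ let $\mathbb D_M=\{|g|<g_0M^{-1/2}\}$. For $f$ holomorphic on $\Omega$ define
\begin{align}\label{norm}
\|f\|=\sup_{\mathfrak r}\,\sup_{M\ge1}\,\inf_{f_M}\Big\{\sup_{\mathbb D_M}|f_M|+e^M\sup_{\mathfrak r\cap\mathbb D_M}|f-f_M|\Big\},
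\end{align}
where $f_M$ ranges over the holomorphic functions on the whole disc $\mathbb D_M$. This norm dominates $\sup|f|$ and is submultiplicative. By Montel's theorem it is lower semicontinuous under pointwise convergence.

Below, $K$ and $c$ are positive constants that may change from line to line. They depend only on $U$, and on $\epsilon$ once it has been fixed in Lemma 2. Dependence on $\delta$ is always shown by a subscript. We write $d(Q,Q')$ for the distance between the centres of two squares.

\begin{theorem}
For $\epsilon$, $\delta$, $g_0$ successively small enough, every $\zeta(Y,\sigma)$ extends holomorphically to $\Omega$. For a single regular square, $\|\zeta\|\le K\delta$. Otherwise,
\begin{align}\label{cluster}
\|\zeta(Y,\sigma)\|\le K^{|Y|}\,\delta^{|N_\sigma\cap Y|}\sum_{\mathcal T}\prod_{\{Q,Q'\}\in\mathcal T}\delta^2e^{-d(Q,Q')/2},
\end{align}
where $\mathcal T$ runs over the sets of pairs of squares that form a spanning tree on the cells of $Y$.
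\end{theorem}

\section{Estimation}

We begin with the cut-off, which uses the finite range decomposition of \cite{B13}. Let $\beta$ be a real even Schwartz function with Fourier transform supported in $[-1,1]$ and with $\int_0^\infty\beta(s)^2s\,ds=1$. For $j\in\mathbb Z$ and $s\in[1,2]$, let $G_j(\cdot,s)$ be the inverse Fourier transform of $\beta(s\sqrt{4^{-j}+|p|^2})$. By the finite propagation speed of the Klein--Gordon equation, it is supported in $|x|\le2$. Each of its derivatives in $(x,s)$ is $O((1+2^{-j})^{-A})$ for every $A$. Fourier transformation gives
\begin{align}
C(x,x')=\sum_{j\in\mathbb Z}\int_1^2s\,ds\int dy\,G_j(2^jx-y,s)\,G_j(2^jx'-y,s).
\end{align}
For $q\in\mathbb Z^2$, expand $\sqrt s\,G_j(2^jx-q-y,s)$ in the orthonormal Legendre basis on $(y,s)\in[0,1]^2\times[1,2]$. Call the coefficients $u_{j,q,l}(x)$, $l\in\mathbb N_0^3$. Parseval's identity gives $C=\sum u_{j,q,l}\otimes u_{j,q,l}$. The function $u_{j,q,l}$ is supported in the disc $|2^jx-q|\le4$. Repeated integration by parts with the Legendre operator gives
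\begin{align}\label{modes}
\|u_{j,q,l}\|_\infty\le K_A(1+2^{-j})^{-A}(1+|l|)^{-A}\quad\text{for every }A.
\end{align}
We define $C^\kappa$ by keeping the terms with $|j|,|l|\le\kappa$.

Fix $\sigma$, $Y$, an ordering of its cells, and $t$. Write $N=N_\sigma\cap Y$. Gradients of functions on $Y$ are taken in the interior of each cell separately.

\begin{lemma}
On $Y\times Y$ we have $C_t=\sum_\nu v_\nu\otimes v_\nu$, for a finite family of real functions with levels $j_\nu\in\mathbb Z$ and thresholds $R_\nu\ge2$, and the following hold.

(i) The function $v_\nu$ is supported in a disc of radius $2^{2-j_\nu}$. For $j\ge0$,
\begin{gather*}
\sum_{j_\nu=j}|v_\nu|\le K,\qquad\sum_{j_\nu=j}R_\nu|v_\nu|\le K(1+j),\\
\sum_{j_\nu<0}R_\nu|v_\nu|\le K,\qquad\sum_\nu e^{-R_\nu^2/2}\le K|Y| .
\end{gather*}

(ii) If $H=\sum\ell_\nu v_\nu$ with $\ell_\nu$ real, then $\int_Y(|\nabla H|^2+H^2)\le\sum\ell_\nu^2$.

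(iii) For $\kappa$ large, depending on $Y$, and distinct $Q',Q\subset Y$, we have $\one_{Q'}C^\kappa\one_Q=\sum_ic_i\,f_i'\otimes f_i$. Here $f_i'$ and $f_i$ are unit vectors of $L^{4k}(Q')$ and $L^{4k}(Q)$, and $\sum|c_i|\le Ke^{-d(Q,Q')}$.
\end{lemma}

\begin{proof}
There are unit vectors $e_1,\dots,e_n\in\mathbb R^n$ with $e_i\cdot e_l=t_i\cdots t_{l-1}$ for $i\le l$. To obtain $e_{i+1}$, add to $t_ie_i$ a vector orthogonal to all earlier ones. With $e(x)=e_i$ on $D_i$ we have $C_t(x,x')=e(x)\cdot e(x')\,C^\kappa(x,x')$.

For each $u=u_{j,q,l}$, form the Gram matrix of $e$ on those squares of $Y$ that meet the disc of $u$. Let $(\theta_{QQ'})$ be its positive square root. Replace $u$ by the functions $u\sum_Q\theta_{QQ'}\one_Q$, one for each such $Q'$, with level $j$ and threshold $2+|j|+|l|$. There are at most $K(1+2^{-j})^2$ of them, and each is bounded by $|u|$. For given $Q'$, $j$, $l$, at most $K(1+4^j)$ values of $q$ occur. Thus \eqref{modes} gives (i).

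For real $f\in L^2(Y)$,
\begin{align}
\Big(\int fH\Big)^2\le\Big(\sum\ell_\nu^2\Big)\int fC_tf\le\Big(\sum\ell_\nu^2\Big)\|fe\|^2_{H^{-1}(\mathbb R^2;\mathbb R^n)} .
\end{align}
By the Riesz theorem, $H=e\cdot\vec H$ on $Y$ for some $\vec H$ with $\|\vec H\|_{H^1}^2\le\sum\ell_\nu^2$. Since $e$ is a constant unit vector on each cell, (ii) follows.

For (iii), first let $d(Q,Q')\le10$. The negative levels contribute at most $K$. At level $j\ge0$, write $\sum u\otimes u$ as the average of $f\otimes f$ over independent signs, where $f=\sum\pm u$. Only modes whose discs meet both squares need be included. Then $|f|\le K$, and $f$ is supported within $K2^{-j}$ of $\partial Q$. So $\|f\|_{4k}^2\le K2^{-j/(2k)}$, which is summable.

If $d(Q,Q')>10$, only negative levels contribute. Their sum converges absolutely, in the projective tensor norm, to $\one_{Q'}C\one_Q$. Near $Q'\times Q$ the kernel $C$ and its derivatives are $O(e^{-d(Q,Q')})$. Multiplying by a smooth cut-off and expanding in a Fourier series gives the bound for $C$, and hence for large $\kappa$.
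\end{proof}

Let $(g,b)\in\Omega$. Call a complex number $\omega$ of modulus one \emph{admissible} if
\begin{align}
|\arg\omega|<\tfrac\pi4-\tfrac\eta2,\qquad|\arg(g\omega)|<2\eta .
\end{align}
The admissible numbers form a nonempty arc, which contains $1$ when $g>0$. With $\rho=|g|^2/g^2$ and $\lambda=g\omega/|g|$ we have
\begin{align}\label{phases}
\rho\lambda^2=\omega^2,\qquad|\lambda-1|\le2\eta,\qquad\re\omega^2\ge\eta/2,\qquad\re(\rho b)\ge\gamma/2 .
\end{align}

We next estimate the factors $\chi$. The definition gives $|\chi(z)|\le|e^{-z^2/2}|$ for $\re z\le0$, and therefore $|\chi(z)|\le1+|e^{-z^2/2}|$ for all $z$. Let $y$ be a real function, $\psi=h+y$ and $B\in\mathbb C$. Consider
\begin{align}
z=\sigma_Q\sqrt b\,(h_Q+\lambda y_Q+gB)/g=\sigma_Q\sqrt b\,(\psi_Q+w)/g,
\end{align}
where $|w|\le2\eta|y_Q|+|gB|$. By \eqref{phases},
\begin{align}\label{zsq}
|g|^2\re z^2\ge\tfrac\gamma4\psi_Q^2-K|w|^2/\gamma .
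\end{align}
We have $|gB|^2\le\eta^2+|gB|^3/\eta$ and $1\le2\psi_Q^2+2y_Q^2+\one_{Q\subset N}$. For small $\epsilon$, the right side of \eqref{zsq} is thus at least
\[
\tfrac\gamma8\psi_Q^2-K\epsilon^2\gamma(y_Q^2+\one_{Q\subset N})-K_{\epsilon,\delta}|gB|^3 .
\]
Suppose $\sigma_Q\psi_Q\le-\frac12$ and $|gB|\le\eta$. Then $|w|\le8\eta|\psi_Q|$, and $\re z\le0$ because $|\arg(\sqrt b/g)|<\frac\pi4$. If instead $|gB|>\eta$, then $\gamma\le K_{\epsilon,\delta}|gB|^3$. In all cases,
\begin{gather}
|\chi(z)|\le2\exp\big\{-|g|^{-2}\Xi_Q+K_{\epsilon,\delta}|g||B|^3\big\},\label{chi}\\
\Xi_Q=\tfrac{\gamma}{64}\one_{\sigma_Q\psi_Q\le-1/2}-K\epsilon^2\gamma\big(y_Q^2+\one_{Q\subset N}\big).\notag
\end{gather}

The next lemma restores the Peierls factor. Its mechanism is that the rotation costs $O(\epsilon\gamma)$ per unit length of contour, while the remaining surface tension is at least of order $\sqrt\epsilon\,\gamma$. Let $P_x^0$ be $P_x$ with $J=0$ and with $U_x$ in place of $\widetilde U_x$. Put
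\begin{align}
\mathcal A_0=|N|+\int_Y(y^2+\one_\Lambda y^{2k}),\qquad\mathcal A=\mathcal A_0+\int_Y|\nabla y|^2 .
\end{align}

\begin{lemma}
There are $\epsilon,c_*>0$, depending only on $U$, such that for all small $\delta$ and all real $y$ of class $H^1$ in each cell,
\begin{align}\label{classical}
\frac{\re\omega^2}2\int_Y(|\nabla y|^2+y^2)+\re\int_Y\rho P_x^0(\lambda y)+\sum_{Q\subset Y\cap\Lambda}\Xi_Q\ \ge\ c_*\gamma\mathcal A .
\end{align}
\end{lemma}

\begin{proof}
Since $\rho\lambda^2=\omega^2$, the term $-\frac12w^2$ of $P^0_x$ cancels the $y^2$ term in the first integral. We may integrate $y\Delta h$ by parts, because $\nabla h$ vanishes near the boundary of every cell. The numbers $\re\rho$ and $\re(\rho\lambda)$ differ from $\re\omega^2$ by at most $4\eta$. Hence the gradient terms satisfy
\begin{align}
\tfrac12\re\omega^2\,|\nabla y|^2+\re(\rho\lambda)\nabla h\cdot\nabla y+\tfrac12\re\rho\,|\nabla h|^2\ge\tfrac\eta8|\nabla\psi|^2-K\eta\one_N .
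\end{align}
The zeros of $U_x$ are nondegenerate, so $U_x'(\psi)^2\le KU_x(\psi)(1+\one_\Lambda|y|)^{2k-2}$. Taylor's formula at $\psi$ and \eqref{phases} give
\begin{align}
\re\big(\rho b\,U_x(h+\lambda y)\big)\ge\tfrac\gamma4U_x(\psi)-K\epsilon^2\gamma(y^2+\one_\Lambda y^{2k}).
\end{align}
The left side of \eqref{classical} is therefore at least $c\gamma\mathcal E-K\epsilon\gamma\mathcal A_0$, where
\begin{align}
\mathcal E=\int_Y\big(\epsilon|\nabla\psi|^2+U_x(\psi)\big)+\#\{Q\subset Y\cap\Lambda:\sigma_Q\psi_Q\le-\tfrac12\}.
\end{align}
It suffices to prove $\mathcal E\ge c\sqrt\epsilon\,\mathcal A_0$ with $c$ independent of $\epsilon$. We can then fix $\epsilon$ so small that half of $c\gamma\mathcal E$ remains, and use $|\nabla y|^2\le2|\nabla\psi|^2+K\one_N$.

Let $\Theta$ be the continuous odd function which equals $1$ on $[1,\infty)$ and whose derivative on $[-1,1]$ is proportional to $\sqrt U$. Then $(\Theta')^2\le KU_x$ and $|\Theta(s)\mp1|\le K|s\mp1|^2$. Set
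\begin{align}
E_Q=\int_Q\big(|\nabla\Theta(\psi)|+U_x(\psi)\big)+\one_{Q\subset\Lambda}\one_{\sigma_Q\psi_Q\le-1/2}.
\end{align}
The arithmetic-geometric mean inequality gives $\mathcal E\ge c\sqrt\epsilon\sum_QE_Q$. It remains to show $\mathcal A_0\le K\sum_QE_Q$.

Let $Q\subset\Lambda$, and let $\alpha$ be the area of $\{x\in Q:\sigma_Q\psi<0\}$. Set $\operatorname{sgn}\psi=\sigma_Q$ where $\psi=0$. Both $|\psi-\operatorname{sgn}\psi|^2$ and $|\Theta(\psi)-\operatorname{sgn}\psi|$ are bounded by $KU(\psi)$. The $L^1$ Poincar\'e inequality for $\Theta(\psi)$ thus gives $\min\{\alpha,1-\alpha\}\le KE_Q$. If $\alpha>\frac12$, it follows that
\[
\sigma_Q\psi_Q\le-1+KE_Q+K\sqrt{E_Q}.
\]
Because of the indicator in $E_Q$, this forces $E_Q\ge c$. So $\alpha\le KE_Q$ in either case, and
\begin{align}\label{well}
\int_Q\big(|\psi-\sigma|^2+\one_\Lambda|\psi-\sigma|^{2k}\big)\le KE_Q .
\end{align}
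For $Q\not\subset\Lambda$, \eqref{well} follows directly from the definition of $U_x$.

If an edge of $\partial\sigma$ separates $Q$ and $Q'$, these squares lie in the same cell. We may therefore apply the Poincar\'e inequality to $\Theta(\psi)$ on the rectangle $Q\cup Q'$. By \eqref{well}, $\Theta(\psi)$ is within $K(E_Q+E_{Q'})$ in $L^1$ of the step function $\sigma$. Hence $E_Q+E_{Q'}\ge c$, and summation over the edges gives $|N|\le K\sum E_Q$. Together with \eqref{well} and $|y|\le|\psi-\sigma|+2\cdot\one_N$, this completes the proof.
\end{proof}

From now on $\epsilon$ is fixed. Let $d\mu^\omega$ be the product of the complex measures $(2\pi)^{-1/2}e^{-s_\nu^2/2}ds_\nu$ on the following contours, oriented from left to right. The contour of $s_\nu$ consists of $[-R_\nu,R_\nu]$ and the two half-lines
\begin{align}
s_\nu=R_\nu\operatorname{sgn}\ell_\nu+\omega\ell_\nu,\qquad\ell_\nu\in\mathbb R\setminus\{0\}.
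\end{align}
Since $R_\nu\re\omega\ge1$, on the half-lines we have
\begin{align}\label{weight}
|e^{-s_\nu^2/2}|\le\exp\big\{-\tfrac12R_\nu^2-|\ell_\nu|-\tfrac12\ell_\nu^2\re\omega^2\big\}.
\end{align}
Let $G$ be a complex function with $\|G\|_{L^{4k}(Q)}\le1/\delta$ for every $Q\subset Y$. Put
\begin{align}
\Phi=G+\sum_\nu s_\nu v_\nu,\qquad T_Q=\Big|\int_QJ\Phi\Big|^2+\sum_{i=1}^{2k}\Big|\int_Q\wick{\Phi^i}\Big|^{2/i}.
\end{align}
The Wick ordering uses $C^\kappa(x,x)=\sum v_\nu(x)^2$.

\begin{lemma}
For $\delta$ and then $g_0$ small enough, $(g,b)\in\Omega$ and $\omega$ admissible,
\begin{align}\label{stab}
\int|d\mu^\omega|\,|F_Y(\Phi)|\,e^{\delta^4\sum_QT_Q}\le K^{|Y|}e^{-c\gamma|N|/|g|^2}.
\end{align}
The integral $\int d\mu^\omega F_Y(\Phi)$ is independent of $\omega$ and holomorphic in $g$, $b$ and $G$. For positive $g,b$ it equals $\int d\mu_t\,F_Y(\phi+G)$.
\end{lemma}

\begin{proof}
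\emph{Step 1: comparison with the classical action.}
Let $y\in\mathbb R$, $B\in\mathbb C$, $v\ge0$ and $V'\ge1+|B|+\sqrt v$. We claim that
\begin{align}\label{point}
|g|^{-2}\big|(e^{-g^2v\partial^2/2}P_x)(\lambda y+gB)-P_x^0(\lambda y)\big|
\le\frac{c_*\gamma}{2|g|^2}\mathfrak a+K(1+\delta V')^{2k},
\end{align}
where $\mathfrak a=\one_N+y^2+\one_\Lambda y^{2k}$. Write $P_x^0=\sum p_iw^i$. Since $U_x(\sigma+w)=\frac12w^2+O(w^3)$,
\[
|p_1|\le K\one_N,\qquad|p_2|\le K(\gamma+\one_N),\qquad|p_i|\le K\one_\Lambda\quad(i\ge3).
\]
Put $s=|g|V'$. The shift and the Wick ordering change the monomial $w^i$, $i\ge1$, by at most $K(|y|^{i-1}s+s^i)$. Young's inequality gives
\begin{gather*}
K\gamma(|y|s+s^2)\le\tfrac16c_*\gamma y^2+K\gamma s^2,\\
K\one_N(s+|y|s+s^2)+K\one_\Lambda\sum_{i=3}^{2k}(|y|^{i-1}s+s^i)\le\tfrac16c_*\gamma\mathfrak a+K_\delta(s^3+s^{2k}).
\end{gather*}
After division by $|g|^2$, the last terms are at most $K(\delta V')^2$ and $K_\delta|g|(V')^{2k}$. We take $g_0$ so small that $K_\delta g_0\le\delta^{2k}$. Finally, $(P_x-P_x^0)/g^2$ has bounded coefficients, with degree at most $2k-2$ in $\Lambda$ and at most $1$ outside. It contributes at most $K(1+\mathfrak a+s^{2k})$. This proves \eqref{point} for small $g_0$.

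\emph{Step 2: the large modes.}
Let $S$ be the set of indices for which $s_\nu$ lies on a half-line. Fix $S$, and fix $s_\nu$ for all $\nu$ in $S'=S\cup\{\nu:j_\nu<0\}$. Set
\begin{gather*}
H=\sum_{\nu\in S}\ell_\nu v_\nu,\qquad y=|g|H,\qquad\xi=\sum_{\nu\notin S'}s_\nu v_\nu,\\
V=1+|G|+\sum_{\nu\in S'}R_\nu|v_\nu| .
\end{gather*}
Then $|\Phi-\omega H-\xi|\le V$ and $\sum_{S'}v_\nu^2\le V^2$. For the indices in $S$ of nonnegative level, H\"older's inequality and Lemma 1(i) give
\[
\Big(\sum R_\nu|v_\nu|\Big)^{4k}\le K\sum2^{j_\nu}R_\nu|v_\nu| .
\]
Each summand on the right has integral at most $K$. Hence
\begin{align}\label{V}
\int_Y(1+\delta V)^{4k}\le K(|Y|+|S|).
\end{align}
Put $L_Q=\|V+|H|\|_{L^{4k}(Q)}+|g|^{-1}\one_{Q\subset N}$. The Sobolev inequality on each square and \eqref{V} give
\begin{align}\label{L}
\delta^4\sum_QL_Q^2\le K\delta^4|g|^{-2}\mathcal A+K(|Y|+|S|).
\end{align}

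\emph{Step 3: the remaining modes.}
The integral over $s_\nu$, $\nu\notin S'$, is a standard Gaussian expectation $\mathbb E$, restricted to the event that all $|s_\nu|\le R_\nu$. Let $\xi_j$ be the part of $\xi$ with levels below $j$; in particular $\xi_0=0$. On this event, $|\xi_j|\le K(1+j)^2$.

Under the unrestricted Gaussian measure, $\mathbb E\xi_j^2\le Kj$. The covariances of $\xi$ and $\xi_j$ are bounded by $K(1+|\ln|x-x'||)$, and they agree for $|x-x'|>2^{3-j}$. By Wick's theorem and hypercontractivity, for $q\ge2$ and $1\le i\le2k$,
\begin{align}\label{hyper}
\Big\|\int_Qf\,(\wick{\xi^i}-\wick{\xi_j^i})\Big\|_{L^q(\mathbb E)}\le Kq^{i/2}2^{-j/2}\|f\|_{L^2(Q)} .
\end{align}
Here each field is ordered with its own variance.

Expand $W_Q(\Phi)$ in Wick powers of $\xi$. The coefficients of the positive powers have $L^2(Q)$ norm at most $KL_Q^{2k}$. Let $W_{Q,j}$ be the same expansion with $\xi_j$ in place of $\xi$, and put
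\begin{align}
O_Q=\sum_{j\ge0}2^{j/4}\big(L_Q^{-2k}|W_Q-W_{Q,j}|+|(\xi-\xi_j)_Q|\big).
\end{align}
Then \eqref{hyper} gives $\|O_Q\|_q\le Kq^k$. Expanding $\wick{\Phi^i}$ in the same way and using \eqref{hyper} with $j=0$ gives $\|T_Q\|_q\le K(q+L_Q^2)$. Summing the exponential series, we get for all sufficiently small $\theta>0$
\[
\mathbb E\,e^{\theta(T_Q+O_Q^{1/k})}\le Ke^{K\theta L_Q^2}.
\]
The modes of $\xi$ have supports of diameter at most $8$. So the variables belonging to the squares in one coset of $10\mathbb Z^2$ are independent. H\"older's inequality over the $100$ cosets yields, for small $\theta$,
\begin{align}\label{expmom}
\mathbb E\exp\Big\{\theta\sum_Q(T_Q+O_Q^{1/k})\Big\}\le K^{|Y|}\exp\Big\{K\theta\sum_QL_Q^2\Big\}.
\end{align}

\emph{Step 4: conclusion.}
Suppose that integers $j_Q\ge0$ satisfy $|W_Q-W_{Q,j_Q}|\le1$ and $|(\xi-\xi_{j_Q})_Q|\le1$. Apply \eqref{point} to the integrand of $W_{Q,j_Q}$, with $V'=K(V+(1+j_Q)^2)$. Apply \eqref{chi} with $B=(\Phi-\omega H)_Q$; its cubic error is at most $\int_Q(1+\delta V')^{2k}$ for small $g_0$. By Lemma 1(ii), Lemma 2 and \eqref{V},
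\begin{align}\label{path}
e^{-\frac12\re\omega^2\sum_S\ell_\nu^2}|F_Y(\Phi)|
\le K^{|Y|+|S|}\exp\Big\{-\frac{c_*\gamma\mathcal A}{2|g|^2}+K\delta^{2k}\sum_Q(1+j_Q)^{4k}\Big\}.
\end{align}
As in Nelson's argument, take for $j_Q$ the least $j$ with $2^{j/4}\ge L_Q^{2k}(1+O_Q)$. Since $k\ge2$,
\[
\delta^{2k}(1+j_Q)^{4k}\le K\delta^4(L_Q^2+O_Q^{1/k}).
\]
Multiply \eqref{path} by $e^{\delta^4\sum T_Q}$ and integrate over the modes outside $S'$, using \eqref{expmom} and \eqref{L}. For small $\delta$ we have $K\delta^4\le c_*\gamma/4$, so the result is at most $K^{|Y|+|S|}e^{-c_*\gamma|N|/(4|g|^2)}$. By \eqref{weight} and Lemma 1(i), the remaining integrations and the sum over $S$ cost at most $\prod_\nu(1+Ke^{-R_\nu^2/2})\le K^{|Y|}$. This proves \eqref{stab}.

We may also take $j_Q=\kappa+1$ in \eqref{path}. The full integrand is then bounded by a constant times $\prod_Se^{-|\ell_\nu|}$, uniformly in $g$, $b$, $G$ and admissible $\omega$. This gives holomorphy. The integrand is entire in the $s_\nu$, so Stokes' theorem applies to the truncated contours as $\omega$ moves along the admissible arc. The boundary terms vanish in the limit by the same bound. Hence the integral is independent of $\omega$. For $g>0$ we may take $\omega=1$.
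\end{proof}

The last lemma converts the norm \eqref{norm} into a remainder estimate.

\begin{lemma}
If $\|f\|<\infty$, there are coefficients $\alpha_i(b)$ such that, on $\Omega\cap\{|g|\le g_0/4\}$,
\begin{align}\label{gevrey}
\Big|f(g,b)-\sum_{i<n}\alpha_i(b)g^i\Big|\le\|f\|\,K^{n+1}(n!)^{1/2}|g/g_0|^n .
\end{align}
\end{lemma}

\begin{proof}
Normalize $\|f\|=1$, fix a ray, and choose $f_M$ so that the braces in \eqref{norm} are at most $2$. Put $d_0=f_1$ and $d_M=f_{M+1}-f_M$. On $\mathbb D_{M+1}$ we have $|d_M|\le4$, and on one radius of this disc $|d_M|\le4e^{-M}$. The two-constants theorem for the slit disc gives $|d_M|\le4e^{-cM}$ on $\frac12\mathbb D_{M+1}$.

Let $x_M=4|g|\sqrt{M+1}/g_0$. The $i$th Taylor term of $d_M$ is at most $4e^{-cM}(x_M/2)^i$. Define $\alpha_i$ as the sum over $M$ of the $i$th Taylor coefficients. Let $M_*$ be the least $M$ with $x_M>1$, and write $f=(f-f_{M_*})+\sum_{M<M_*}d_M$.

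For $M<M_*$, the Taylor remainder of order $n$ of $d_M$ is at most $8e^{-cM}x_M^n$. For $M\ge M_*$, the sum of its first $n$ Taylor terms has the same bound. Also $|f-f_{M_*}|\le2e^{-M_*}x_{M_*}^n$. Summing over $M$ gives \eqref{gevrey} on the ray.

It remains to see that $\alpha_n$ does not depend on $\arg g$. Assume this for the lower coefficients. Then $\alpha_n$ is the uniform limit, as $s\downarrow0$, of $(sg)^{-n}(f(sg,b)-\sum_{i<n}\alpha_i(sg)^i)$. It is thus holomorphic in $g$ and constant on rays, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Take $\kappa$ large. By Lemma 1(iii), each $\mathcal L_{Q_i',Q_i}$ in \eqref{tree} is a sum of products of two directional derivatives. Represent both derivatives by Cauchy integrals of radius $c\delta^{-1}e^{-d(Q_i',Q_i)/4}$. The squares $Q_i$ are distinct. So for small $c$, the total shift $G$ has $L^{4k}$ norm less than $1/\delta$ in every square. The last integral in \eqref{tree} becomes a superposition of the functions
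\[
f=\int d\mu^\omega F_Y(\Phi)
\]
of Lemma 3. The measure of this superposition is independent of $g$ and $b$, and its total variation is at most $\prod_iK\delta^2e^{-d(Q_i',Q_i)/2}$. This gives the continuation to $\Omega$.

Fix a ray, an admissible $\omega$ and $M\ge1$. If $N\ne\varnothing$, take $f_M=0$. For small $g_0$, \eqref{stab} gives $e^M|f|\le K^{|Y|}\delta^{|N|}$ on $\mathfrak r\cap\mathbb D_M$.

If $N=\varnothing$, then
\begin{align}
W_Q(g)=\int_Q\wick{\big(\tfrac{b-1}2\Phi^2+\one_\Lambda b\,(e^{a\partial^2/2}I_g)(\sigma\Phi)-gJ\sigma\Phi\big)}
\end{align}
is a polynomial in $g$. Let $\mathcal C_M$ be the set on which $T_Q\le\delta^{-5}M$ for all $Q\subset Y$. It does not depend on $g$, so
\begin{align}
f_M(g)=\int_{\mathcal C_M}d\mu^\omega\,e^{-\sum_QW_Q(g)}
\end{align}
is entire. In $W_Q(g)-W_Q(0)$ the coefficient of $\wick{\Phi^i}$ is $O(|g|^{\max\{1,i-2\}})$. For small $g_0$ it follows that, on $\mathcal C_M$,
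\begin{align}\label{disc}
|W_Q(g)-W_Q(0)|\le\tfrac12\delta^4(1+T_Q),\qquad g\in\delta^{-1}\mathbb D_M .
\end{align}
For $g\in\mathfrak r\cap\mathbb D_M$ we also have $|g\Phi_Q|\le\eta$ on $\mathcal C_M$. By \eqref{zsq} with $y=0$ and the identity $1-\chi(z)=\chi(-z)$, each factor $\chi$ then satisfies
\begin{align}\label{chione}
|\chi-1|\le e^{-c\gamma/|g|^2}\le\delta e^{-M}.
\end{align}
Using \eqref{disc} and \eqref{chione}, compare the integrand of $f_M(g)$ with $F_Y$ at any one point of $\mathfrak r\cap\mathbb D_M$. Then \eqref{stab} gives the first bound in
\begin{align}\label{approx}
\sup_{\delta^{-1}\mathbb D_M}|f_M|\le K^{|Y|},\qquad
\sup_{\mathfrak r\cap\mathbb D_M}|f-f_M|\le K^{|Y|}\delta e^{-M}.
\end{align}
The second bound also follows from \eqref{stab}. On $\mathcal C_M$ we use \eqref{chione}, and off $\mathcal C_M$ we use $e^{-\delta^4\sum T_Q}\le e^{-M/\delta}\le\delta e^{-M}$.

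The approximants $f_M$ are measurable in $t$ and in the Cauchy variables, so they can be integrated along with $f$. For a fixed tree, the integrals $\int dt\prod_i(t_{\pi(i)}\cdots t_{i-2})$ sum to $1$ over the compatible orderings \cite{BF84}. This proves \eqref{cluster} with the cut-off.

For a single regular square, take $G=0$. By \eqref{approx} and Schwarz's lemma,
\[
|f_M(g)-f_M(0)|\le K\delta|g|\sqrt M/g_0\le K\delta\quad\text{on }\mathbb D_M .
\]
Hence $f$ has a limit $f(0)=\lim_Mf_M(0)$ as $g\to0$, uniformly over rays, and $|f(0)-f_M(0)|\le K\delta$. As in Lemma 4, the limit is independent of $\arg g$. On the positive ray we take $\omega=1$ and find
\[
f(0)=\Big\langle\exp\Big\{-\frac{b-1}2\int_Q\wick{\phi^2}\Big\}\Big\rangle=1+O(\delta),
\]
since $\one_QC^\kappa\one_Q$ is bounded in Hilbert--Schmidt norm. Thus $\|f-1\|\le K\delta$.

Finally, let $g,b$ be positive. The cut-off $W_Q$ is the conditional expectation of the original one given the retained modes, and it converges in $L^2$ as $\kappa\to\infty$. By Nelson's estimate and the smallness of $b-1$, the original $e^{-\re\sum W_Q}$ is integrable for any set of squares. Jensen's inequality then shows that the cut-off exponentials are uniformly integrable. Since $0\le\chi\le1$ on the real axis, all $\langle F_Y\rangle$ converge, and so do the cumulants. Vitali's theorem and the lower semicontinuity of the norm remove the cut-off.
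\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $\bar\zeta(Y,\sigma)$ be the bound in Theorem 2. It depends only on $Y$ and the contours in $Y$, and it is translation invariant. We first show that
\begin{align}\label{sum1}
\sum_{(Y,\sigma):\ N_\sigma\subset Y,\ Q\subset Y}\bar\zeta(Y,\sigma)\,e^{|\widehat Y|/8}\le K\delta .
\end{align}
For every tree, $|\widehat Y|\le|Y|+2\sum_{\mathcal T}d$. We are thus summing over trees with weight $\delta^2e^{-d/4}$ for a line, $\mathsf c(D)=K$ for a regular square, and $\mathsf c(D)=(K\delta)^{|D|}$ for a contour with support $D$. At most $K^s$ contours have a support of area $s$ containing $Q$. Hence $\sum_{D\supset Q}\mathsf c(D)e^{|D|}\le K_1$ for a constant $K_1$, and the contours contribute at most $K\delta$ to this sum.

Let $\Sigma_p$ be the sum over trees of depth at most $p$ whose root contains $Q$. By induction, for small $\delta$,
\[
\Sigma_{p+1}\le\sum_{D\supset Q}\mathsf c(D)\exp\{K\delta^2|D|\Sigma_p\}\le K_1 .
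\]
Subtracting $1$ from the exponential shows that the trees with at least one line contribute at most $K\delta^2$. A single regular square contributes $K\delta$ by Theorem 2. This proves \eqref{sum1}.

By translation invariance, replacing the condition $Q\subset Y$ by $Q\subset\widehat Y$ costs a factor $|\widehat Y|$. We absorb it by lowering $\frac18$ to $\frac1{10}$. Let $\bar{\mathsf w}(X)$ be the majorant of $\|\mathsf w(X)\|$ obtained by inserting $\bar\zeta$ in \eqref{gas} and dropping the signs and volume restrictions. The same induction on depth, applied to spanning trees of the overlap graph of the $\widehat Y_l$, gives
\begin{align}\label{KP}
\sum_{X\supset Q}\bar{\mathsf w}(X)\,e^{|X|/20}\le K\delta\le\tfrac1{40}.
\end{align}
We now fix $\delta$ and $g_0$.

Under \eqref{KP}, the Koteck\'y--Preiss theorem (\cite{KP86}, \cite[Theorem 5.4]{FV17}) states that the sum \eqref{gas} is the exponential of its Ursell series $\sum\mathsf u(X_1,\dots,X_n)\prod\mathsf w(X_i)$, and that
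\begin{align}\label{ursell}
\sum_{n\ge1}\ \sum_{X_1\cup\dots\cup X_n\supset Q}|\mathsf u(X_1,\dots,X_n)|\prod_i\bar{\mathsf w}(X_i)e^{|X_i|/40}\le1 .
\end{align}
The coefficients $\mathsf u$ include the factor $1/n!$, and vanish unless the overlap graph of the $X_i$ is connected. Since our norm is submultiplicative, the series converges in it.

Only terms meeting $\Lambda$ contribute to $\ln(Z_{\Lambda,\Lambda'}/Z_{\varnothing,\Lambda'})$. Those inside $\Lambda$ are translation invariant. By \eqref{ursell}, the others sum to $O(|\partial\Lambda|)$. Therefore
\begin{align}\label{Fp}
\widetilde{\mathcal F}_\Lambda(g,b)=\frac1{b|\Lambda|}\lim_{\Lambda'}\ln\frac{Z_{\Lambda,\Lambda'}}{Z_{\varnothing,\Lambda'}}
\end{align}
is bounded in norm and converges on $\Omega$ as $\Lambda\uparrow\mathbb R^2$.

For the Schwinger functions, first let $f_i$ be supported in $Q_i^*$ with $\|f_i\|_\infty\le1$, and let $|\tau_i|\le1/r$. The source and the signs affect $\mathsf w(X)$ only if the bounding rectangle of $X$ contains some $Q_i^*$. So \eqref{ursell} gives
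\[
\|\ln(Z^*/Z_{\Lambda,\Lambda'})\|\le Kr,
\]
whatever the positions of the $Q_i^*$. Each term of the series is eventually constant as $\Lambda'$ and then $\Lambda$ increase, so both limits exist. We apply Cauchy's formula in \eqref{source} and decompose general test functions over the squares. This gives
\begin{align}
\Big\|\lim_{\Lambda'}S_{r,\Lambda,\Lambda'}(f_1,\dots,f_r)\Big\|\le(Kr)^r\prod_i|f_i|_*,\qquad|f|_*=\sum_Q\sup_Q|f|,
\end{align}
together with convergence as $\Lambda\uparrow\mathbb R^2$. For $f\in\mathcal G$, the map $b\mapsto f^{[\sqrt b]}$ is holomorphic and bounded in $|\cdot|_*$ on $|\ln b|<3\gamma$. Hence
\begin{align}\label{FS}
\widetilde{\mathcal F}_\Lambda(g,b)=\lim_{\Lambda'}S_{r,\Lambda,\Lambda'}\big(f_1^{[\sqrt b]},\dots,f_r^{[\sqrt b]}\big)
\end{align}
is also holomorphic, bounded in norm and convergent on $\Omega$. In both cases \eqref{Fp} and \eqref{FS}, call the limit $\widetilde{\mathcal F}$. Then $\|\widetilde{\mathcal F}\|<\infty$, and $\lim\mathcal F_\Lambda=\widetilde{\mathcal F}(g,1)$ for $g>0$.

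Now let $m\ge1$ be rational and close to $1$. Let $\Lambda$ increase along squares for which $m\Lambda$ also has integer corners. For $g>0$, \eqref{scaling} says that $\widetilde{\mathcal F}_\Lambda(g,m^2)=\widetilde{\mathcal F}_{m\Lambda}(g,1)$. Thus $\widetilde{\mathcal F}(g,m^2)=\widetilde{\mathcal F}(g,1)$. The identity theorem gives $\partial_b\widetilde{\mathcal F}=0$, first for $g>0$ and then on all of $\Omega$. The sections of $\Omega$ at fixed $g$ are connected, so $\widetilde{\mathcal F}$ is a function of $g$ alone.

The section $b=e^{2i\gamma}$ contains every ray with $0\le\arg g<\frac\pi4+\frac\eta2$, and the section $b=e^{-2i\gamma}$ contains the conjugate rays. Hence $\mathcal F(\hbar)=\widetilde{\mathcal F}(\sqrt\hbar)$ is holomorphic in the sector of Theorem 1, with $\hbar_0=g_0^2/16$. Both sections contain the positive ray, so \eqref{gevrey} holds throughout the sector with a single sequence $\alpha_i$.

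At $b=1$ and $g>0$, \eqref{gevrey} holds for $\mathcal F_\Lambda$ uniformly in $\Lambda$, with its Taylor coefficients. By induction on the order, convergence of $\mathcal F_\Lambda$ implies that these coefficients converge to the $\alpha_i$. Thus $\alpha_{2i+1}=0$ and $\alpha_{2i}=a_i$. Applying \eqref{gevrey} at order $2n$ and using $((2n)!)^{1/2}\le2^nn!$, we obtain \eqref{main}.
\end{proof}

\end{document}
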